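# Hölder stability in the Calderón problem for the p-Laplacian

Claude

*Autonomous unpublished manuscript*

**Abstract.** Calderón's inverse conductivity problem is only logarithmically stable. We show that this obstruction disappears for the weighted $p$-Laplace equation with $p\ne2$. In the plane, every weight with an a priori $C^k$ bound is determined with Hölder stability by boundary power measurements. In higher dimensions the same holds for all pairs of weights near a constant. The exponent is $1-O(1/k)$, and this order is optimal. The proof combines the monotonicity principle for the Dirichlet energy with the observation that the power density of a solution is singular at a critical point.

## 1. Introduction

Let $\Omega\subset\mathbb R^n$, $n\ge2$, be a bounded domain with smooth boundary, and let $1<p<\infty$. We write the conductivity as $e^g$. A *$g$-solution* is a real weak solution of
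$$\operatorname{div}(e^g|\nabla u|^{p-2}\nabla u)=0 .$$
Its *power density* is $P_g[u]=e^g|\nabla u|^p$. The Dirichlet-to-Neumann (DN) map $\Lambda_g$ sends $f=u|_{\partial\Omega}$ to $e^g|\nabla u|^{p-2}\partial_\nu u$. It maps $\mathcal X=W^{1-1/p,p}(\partial\Omega)/\mathbb R$ into $\mathcal X'$.

Salo and Zhong [SZ] introduced the problem of recovering $g$ from $\Lambda_g$ and proved boundary determination. They listed interior uniqueness and stability among the open questions.

**Previous results.** For $p\neq2$, Guo, Kar and Salo [GKS] proved uniqueness for ordered weights, in the plane or near a constant. Cârstea and Feizmohammadi [CF] proved uniqueness for all smooth weights in the plane. For $n\ge3$, Lin and Lin [LL] proved local rigidity at weights constant in one direction. Qiu, Xu, Zhao and Zhou [QXZZ] proved uniqueness for all smooth weights when $n\ge3$, and they cite an independent preprint of Colbrook. These results are qualitative. To my knowledge, no interior stability estimate is known for $p\ne2$, even a logarithmic one.

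For $p=2$, logarithmic stability holds [A, BFR]. Mandache [M] showed that it cannot be improved to Hölder stability under any $C^k$ bound, even near a constant.

**The data.** Following Corbo Esposito, Faella, Piscitelli, Prakash and Tamburrino [CFPPT], we work with the minimal energy
$$E_g(f)=\min\Big\{\frac1p\int_\Omega e^g|\nabla v|^p:\ v|_{\partial\Omega}=f\Big\}.$$
Their principle is that this energy is monotone in the material law and is a boundary measurement. For power laws it reads
$$g_1\le g_2\Rightarrow E_{g_1}\le E_{g_2},\qquad dE_g=\Lambda_g,\qquad E_g(f)=\int_0^1\langle\Lambda_g(tf),f\rangle\,dt=\tfrac1p\langle\Lambda_gf,f\rangle. \tag{1}$$
These facts hold for all $p>1$. For the second, note that $t\mapsto E_g(f+t\phi)$ is convex and is touched from above at $t=0$ by the energy of $u+t\phi$.

Define
$$d(g_1,g_2)=\sup_{0\ne f\in\mathcal X}\Big|\log\frac{E_{g_1}(f)}{E_{g_2}(f)}\Big| .$$
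By monotonicity,
$$d(g_1,g_2)\le\|g_1-g_2\|_{L^\infty(\Omega)}. \tag{2}$$
If $\|g_j\|_\infty\le M$, then (1) also gives $d(g_1,g_2)\le C\sup_{\|f\|_{\mathcal X}=1}\|\Lambda_{g_1}f-\Lambda_{g_2}f\|_{\mathcal X'}$. So the estimates below also hold with this operator norm in place of $d$.

**New results.** We show that (2) can almost be reversed. From now on $p\ne2$.

**Theorem A.** *Let $n=2$ and*
$$\beta=\frac{p\,\big(p+\sqrt{p^2+12(p-1)}\big)}{6(p-1)} .$$
*There is $k_0(p)$ such that for every integer $k\ge k_0$ and every $M>0$ there is $C=C(\Omega,p,k,M)$ with*
$$\|g_1-g_2\|_{L^\infty(\Omega)}\le C\,d(g_1,g_2)^{\theta},\qquad \theta=\frac{k}{k+\beta+3n/2}, \tag{3}$$
*whenever $\|g_1\|_{C^k(\overline\Omega)},\|g_2\|_{C^k(\overline\Omega)}\le M$.*

**Theorem B.** *Let $n\ge3$. There are $\beta>0$ and $k_0$, depending only on $n$ and $p$, with the following property. For $k\ge k_0$ and $M>0$ there are $\varepsilon,C>0$ such that (3) holds whenever $\|g_j\|_{C^k(\overline\Omega)}\le M$ and $\|g_j\|_{L^\infty}\le\varepsilon$ for $j=1,2$.*

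In both theorems the exponent cannot exceed $k/(k+n)$ (Section 2). Theorem A answers the stability question in the plane, with no smallness or ordering assumption. For $n\ge3$, I do not prove stability for weights far from constants.

**Method.** Monotonicity shows that the data control $\int(g_2-g_1)P_{g_1}[u]$ up to a quadratic error, for *every* solution $u$. The uniqueness proofs in [CF, LL, QXZZ] start from solutions without critical points. We instead place a critical point at a variable interior point $y$. For $p\neq2$ the power density is not smooth at $y$, and these densities form the kernel of an elliptic pseudodifferential system. Inverting it loses only finitely many derivatives. The final passage from a linear estimate to a Hölder estimate follows the scheme of Stefanov and Uhlmann [StU].

## 2. Reduction to a linear estimate

Functions $h\in L^\infty(\Omega)$ are extended by zero, and $\|\cdot\|_s$ is the norm of $H^s(\mathbb R^n)$. Put
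$$N_g(h)=\sup_u\frac{\big|\int_\Omega h\,P_g[u]\big|}{\int_\Omega P_g[u]},$$
where $u$ runs over the nonconstant $g$-solutions in $W^{1,p}(\Omega)$. The next lemma is a multiplicative form of the monotonicity inequality of [BKS].

**Lemma 1.** *For $g,h\in L^\infty(\Omega)$ we have $N_g(h)\le d(g,g+h)+c_p\|h\|_{L^\infty}^2$.*

*Proof.* Let $u$ and $v$ be the solutions for $g$ and $g+h$ with the same nonconstant trace $f$. Let $\mathbb P$ be the probability measure on $\Omega$ proportional to $P_g[u]\,dx$. We claim that
$$\Big(\int e^{-h/(p-1)}d\mathbb P\Big)^{-(p-1)}\le\frac{E_{g+h}(f)}{E_g(f)}\le\int e^h\,d\mathbb P. \tag{4}$$
The upper bound holds because $u$ is a competitor for $E_{g+h}(f)$. The lower bound follows from Hölder's inequality:
$$pE_g(f)=\int e^g|\nabla u|^{p-2}\nabla u\cdot\nabla v\le\big(pE_{g+h}(f)\big)^{1/p}\Big(\int e^{-h/(p-1)}P_g[u]\Big)^{(p-1)/p}.$$

The second derivative of $t\mapsto\log\int e^{th}d\mathbb P$ is a variance of $h$, so it is at most $\|h\|_{L^\infty}^2$. Taking logarithms in (4) therefore gives
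$$-\frac{\|h\|_{L^\infty}^2}{2(p-1)}\le\log\frac{E_{g+h}(f)}{E_g(f)}-\int h\,d\mathbb P\le\frac{\|h\|_{L^\infty}^2}{2}.\qquad\square$$

Put $m=n+\beta$, where for $n\ge3$ the number $\beta$ is fixed in Section 3. Sections 3–7 prove the following two statements.

**Proposition 2.** *There is an integer $k_1=k_1(n,p)\ge8$ with the following property. Let $g_0\in C_b^{k_1}(\mathbb R^n)$, with $g_0=0$ if $n\ge3$. Then there is $C$ such that*
$$\|h\|_{-m}\le C\,N_g(h)$$
*for all $h\in L^\infty(\Omega)$ and all $g$ in a $C_b^{k_1}$-neighbourhood of $g_0$.*

**Proposition 3.** *If $n=2$, $g_1,g_2\in C^3(\overline\Omega)$ and $\Lambda_{g_1}=\Lambda_{g_2}$, then $g_1=g_2$.*

For smooth weights, Proposition 3 is the theorem of [CF].

*Proof of Theorems A and B.* Take $k_0>\max(k_1,m+n/2)$, so that $1/\theta<2$. Extend weights to $\mathbb R^n$ by a fixed linear extension operator that is bounded in $C^{k_1}$ and $C^k$.

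Suppose the theorem fails. Then there are pairs $g_j,g_j'$, bounded by $M$ in $C^k$, with
$$t_j:=\|g_j'-g_j\|_{L^\infty(\Omega)}>j\,d(g_j,g_j')^\theta .\tag{5}$$
In Theorem B we may also assume $g_j,g_j'\to0$ uniformly on $\Omega$. Along a subsequence, $g_j\to g_0$ and $g_j'\to g_0'$ in $C^{k_1}$. In Theorem B both limits vanish. In Theorem A, (2) and (5) give $d(g_0,g_0')=0$, so $g_0=g_0'$ by (1) and Proposition 3. In both cases $t_j\to0$.

Let $h_j=(g_j'-g_j)1_\Omega$. By interpolation, $\|\nabla h_j\|_{L^\infty(\Omega)}\le Ct_j^{1-1/k}$. Hence $\Omega$ contains a ball of radius $r=ct_j^{1/k}$ on which $|h_j|\ge t_j/2$. A standard bump function of height one on this ball has $H^m$ norm at most $Cr^{n/2-m}$. Testing $h_j$ against it gives
$$\|h_j\|_{-m}\ge c\,t_jr^{m+n/2}=c\,t_j^{1/\theta}.$$
By Proposition 2 and Lemma 1,
$$c\,t_j^{1/\theta}\le d(g_j,g_j')+c_pt_j^2 .$$
For large $j$ the last term can be absorbed, which contradicts (5). $\square$

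**Optimality.** Let $g_1=0$ and $g_2=r^k\phi((x-x_0)/r)$, where $x_0\in\Omega$ and $\phi\ge0$ is a small bump function supported in the unit ball. The interior gradient bound for $p$-harmonic functions gives $\mathbb P(B_r(x_0))\le Cr^n$ in (4), uniformly in $f$. Thus $d(g_1,g_2)\le Cr^{k+n}$, and no exponent above $k/(k+n)$ is possible.

**General laws.** Let $\sigma(x,|\nabla u|)$ be a conductivity as in [CFPPT], with averaged DN map $\overline\Lambda_\sigma f=\int_0^1\Lambda_\sigma(tf)\,dt$. Suppose $\sigma(x,s)/s^{p-2}\to e^{g(x)}$ uniformly as $s\to\infty$, as for polynomial laws. For every $\epsilon>0$, the energy density differs from $e^gs^p/p$ by at most $\epsilon s^p+C_\epsilon$. The minimal energy equals $\langle\overline\Lambda_\sigma f,f\rangle$ by [CFPPT], so
$$t^{-p}\langle\overline\Lambda_\sigma(tf),tf\rangle\to E_g(f)\qquad(t\to\infty).$$
Hence Theorems A and B hold for the leading coefficients of two such laws, with $d$ replaced by $\sup_f\big|\log\big(\langle\overline\Lambda_{\sigma_1}f,f\rangle/\langle\overline\Lambda_{\sigma_2}f,f\rangle\big)\big|$.

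## 3. The power density at a critical point

A *cone* is a $p$-harmonic function $U\in C^1(\mathbb R^n)$ that is positively homogeneous of some degree $\lambda>1$ and has $\nabla U\neq0$ away from $0$. It is real analytic away from $0$. Homogeneous solutions go back to Krol' and Aronsson; see [KS] for cones in higher dimensions. We include a short existence proof.

**Lemma 4.** *(a) For $n\ge3$ there is an axially symmetric cone.*

*(b) If $U$ is a planar or axially symmetric cone, then $\Gamma=|\nabla U|^p$ is not a polynomial.*

*Proof.* Write $U=r^\lambda f(\vartheta)$, where $\vartheta$ is the polar angle. Put
$$\lambda f=\rho\cos\psi,\qquad f'=-\rho\sin\psi,\qquad \tau=\rho'/\rho,\qquad \mu=(\lambda-1)(p-1)+n-1 .$$
Then $|\nabla U|=r^{\lambda-1}\rho$. The compatibility of the first two formulas and the $p$-Laplace equation read
$$\tau\cos\psi=(\psi'-\lambda)\sin\psi,\qquad (p-1)\tau\sin\psi+(\psi'-\mu)\cos\psi+(n-2)\cot\vartheta\sin\psi=0. \tag{6}$$
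With $J=\cos^2\psi+(p-1)\sin^2\psi$, this system is equivalent to
$$J\psi'=\lambda(p-1)\sin^2\psi+\mu\cos^2\psi-(n-2)\cot\vartheta\sin\psi\cos\psi, \tag{7}$$
$$J\tau=(\mu-\lambda)\sin\psi\cos\psi-(n-2)\cot\vartheta\sin^2\psi. \tag{8}$$

(a) Equation (7) has a Briot–Bouquet singularity at $\vartheta=\psi=0$, with exponent $-(n-2)$. This exponent is not a positive integer. So for each $\lambda\ge1$ there is a unique analytic solution with $\psi(0)=0$. It is odd, depends continuously on $\lambda$, and continues to $\vartheta=\pi/2$. It is positive for $\vartheta>0$, since $\psi'>0$ wherever $\psi=0$.

For $\lambda=1$ the solution is $\psi=\vartheta$. For large $\lambda$ we have $\psi'\ge c\lambda-C$ on $[\pi/4,\pi/2]$. Hence $\psi(\pi/2)=\pi$ for some $\lambda>1$. The solution then extends to $[0,\pi]$ with $\psi(\pi-\vartheta)=2\pi-\psi(\vartheta)$. Define $\rho>0$ by (8). The function $f=\lambda^{-1}\rho\cos\psi$ is analytic and even about both poles, so $r^\lambda f$ is a cone.

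(b) Suppose $\Gamma$ is a polynomial. Then $G=\rho^p$ is a positive trigonometric polynomial and $\tau=G'/(pG)$.

First let $G$ be nonconstant. It has a nonreal zero $\vartheta_0\in\mathbb C$, which is a pole of $\tau$. On a real interval where $\cos\psi\ne0$, the function $T=\tan\psi$ satisfies, by (8) and (6),
$$\tau\big(1+(p-1)T^2\big)=(\mu-\lambda)T-(n-2)T^2\cot\vartheta,\qquad \tau(1+T^2)=T\big(T'-\lambda(1+T^2)\big).$$
The first equation is a quadratic in $T$ with meromorphic coefficients. So $T$ continues analytically along a path to points arbitrarily near $\vartheta_0$, and both equations persist.

Divide the first equation by $\tau$. Its two roots are then seen to be holomorphic at $\vartheta_0$, with $T(\vartheta_0)^2=-1/(p-1)$. Therefore
$$1+T(\vartheta_0)^2=\frac{p-2}{p-1}\ne0 .$$
The left side of the second equation has a pole at $\vartheta_0$, while the right side is holomorphic there. This is a contradiction.

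Now let $G$ be constant, so that $\tau=0$. Since $\mu>0$, (6) shows that $\sin\psi\not\equiv0$. On an interval where $\sin\psi\neq0$ we get
$$\psi'=\lambda,\qquad (\mu-\lambda)\cot\psi=(n-2)\cot\vartheta .$$
For $n=2$ this is impossible, because $\mu-\lambda=(\lambda-1)(p-2)\ne0$. For $n\geq3$, comparing the poles of the two sides gives $\lambda=1$, again a contradiction. $\square$

Part (b) is the only place where $p\ne2$ is used. For $n\ge3$ we fix a cone from (a) and set $\beta=p(\lambda-1)$.

Suppose $\Gamma$ as in (b) has degree $\beta$. On $\mathbb R^n\setminus\{0\}$, its Fourier transform $\widehat\Gamma$ is homogeneous of degree $-m$. It is real analytic there, because $\Gamma$ is homogeneous and analytic away from $0$ [H, §8.4]. By (b) it does not vanish identically there, so it vanishes on no open subset of the sphere. By compactness, every neighbourhood of $I$ in $SO(n)$ contains finitely many rotations $R_i$ with
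$$\sum_i|\widehat\Gamma(R_i\xi)|^2>0\qquad\text{for all }\xi\ne0. \tag{9}$$

## 4. Planar solutions with one prescribed critical point

We use the quasiregularity of the gradient and the hodograph method, as in [IM] and [AIM, Ch. 16]. All facts on quasiconformal maps used here are in [AIM].

**Lemma 5.** *Let $g\in C^j(\mathbb R^2)$, $j\ge3$, and let $D$ be a disc centred at $0$.*

*(a) There is a $g$-solution in $D$ without critical points.*

*(b) There are a $g$-solution $u$ in $D$ whose only critical point is $0$, a cone $U$ of degree $\lambda=1+\beta/p$, and $\eta_0>0$ such that*
$$\nabla^i(u-U)=O(|x|^{\lambda+\eta_0-i})\quad\text{as }x\to0,\qquad 0\le i\le j .$$

*Proof. Step 1: existence.* Consider a vector field $V=e^{s+i\alpha}$. Let $\partial_\parallel$ and $\partial_\perp$ be the derivatives in the directions $e^{i\alpha}$ and $ie^{i\alpha}$. The equations $\operatorname{curl}V=0$ and $\operatorname{div}(e^g|V|^{p-2}V)=0$ read
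$$\partial_\parallel\alpha=\partial_\perp s,\qquad (p-1)\partial_\parallel s+\partial_\perp\alpha=-\partial_\parallel g .$$
Put $a=\sqrt{p-1}$, $\kappa=(1-a)/(1+a)$ and $W=as-i\alpha$. The system becomes $(a\partial_\parallel+i\partial_\perp)W=-\partial_\parallel g$, that is,
$$\bar\partial W-\kappa q\,\partial W=-\frac{\bar\partial g+q\,\partial g}{1+a},\qquad q=e^{\overline W-W}. \tag{10}$$

Let $\mathcal C=\{q\in L^2(D):|q|\le1\}$, and extend its elements by zero. For $q\in\mathcal C$, let $\chi$ be the principal quasiconformal solution of $\bar\partial\chi=\kappa q\,\partial\chi$. Let $\omega$ solve the first equation in (10) with this $q$, with right side cut off to $D$. We take the solution given by the Cauchy transform and the Neumann series of the Beurling transform. Subtract constants so that $\chi(0)=\omega(0)=0$.

For some $r>2$, the map $q\mapsto(\chi,\omega)$ is bounded and continuous from $\mathcal C$ to $W^{1,r}(D)$. Its image is precompact in $C(\overline D)$, and all limits of the maps $\chi$ are homeomorphisms. By dominated convergence,
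$$q\mapsto(\bar\chi/\chi)\,e^{\bar\omega-\omega}$$
is a continuous map of $\mathcal C$ into a compact subset of $\mathcal C$. Schauder's theorem gives a fixed point. Then $W=\log\chi+\omega$ solves (10) locally in $D\setminus\{0\}$.

The corresponding field $V$ is single valued and continuous, and it vanishes only at $0$. By continuity both equations for $V$ hold across $0$. So $V=\nabla u$ for a $g$-solution $u$ with $u(0)=0$. Omitting $\chi$ from the construction proves (a).

*Step 2: asymptotics of $Z=\chi^{-1}$.* This map satisfies $\bar\partial Z=-\kappa(q\circ Z)\overline{\partial Z}$. Write its variable as $\zeta=e^{t+i\vartheta}$ and work on a half-cylinder $t<t_0$. Since $\omega$ and $Z$ are Hölder continuous, $q\circ Z=e^{-2i\vartheta}+O(e^{\delta t})$ for some $\delta>0$.

Put $\phi=\phi_1+i\phi_2=e^{i\vartheta}Z$. Separating real and imaginary parts gives
$$\partial_t\phi-S\phi=F,\qquad |F|\le Ce^{\delta t}(|\phi|+|\nabla_{t,\vartheta}\phi|),$$
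where
$$S\phi=\big(a(\partial_\vartheta\phi_2-\phi_1),\ -a^{-1}(\partial_\vartheta\phi_1+\phi_2)\big).$$
The operator $S$ on the circle is self-adjoint for the squared norm $\int(a^{-1}\phi_1^2+a\phi_2^2)$, and it has discrete spectrum. An eigenfunction with eigenvalue $\sigma$ has the form $c_1e^{iN\vartheta}+c_2e^{-iN\vartheta}$, where $N\ge0$ is an integer and
$$(\sigma+a)(\sigma+a^{-1})=N^2. \tag{11}$$

Let $\sigma=\sup\{\nu:\phi\in e^{\nu t}L^2\}$. Both $Z$ and $\chi$ are Hölder continuous, so $0<\sigma<\infty$. Caccioppoli's inequality for $Z$ gives $F\in e^{\nu t}L^2$ for all $\nu<\sigma+\delta$. Choose such a $\nu>\sigma$ with no eigenvalue of $S$ in $(\sigma,\nu]$.

The Fourier transform in $t$ gives $\tilde\phi\in e^{\nu t}L^2$ with $(\partial_t-S)\tilde\phi=F$. Expand $\phi-\tilde\phi$ in eigenfunctions of $S$. Eigenvalues below $\sigma$ cannot occur, and those above $\nu$ contribute an element of $e^{\nu t}L^2$. Hence
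$$\phi-e^{\sigma t}\phi_0(\vartheta)\in e^{\nu t}L^2,\qquad S\phi_0=\sigma\phi_0 .$$
Here $\phi_0\ne0$ by the definition of $\sigma$.

Thus, as $r\to0$, the maps $r^{-\sigma}Z(r\zeta)$ converge in $L^2_{\rm loc}$ to $Z_0=e^{\sigma t-i\vartheta}\phi_0$, at the rate of a positive power of $r$. They are uniformly quasiconformal, hence locally uniformly Hölder continuous. So the convergence is locally uniform, again at a power rate.

The nonconstant limit $Z_0$ is a quasiconformal homeomorphism. Therefore $\phi_0$ has winding number $2$, and $N=2$ in (11). Solving (11) gives $1/(a\sigma)=\beta/p$.

*Step 3: asymptotics of $u$.* The map $\chi_0=Z_0^{-1}$ is homogeneous of degree $1/\sigma$ and locally Hölder continuous. So $\chi=\chi_0+O(|x|^{1/\sigma+\delta'})$ for some $\delta'>0$. Consequently
$$\nabla u=|\chi_0|^{1/a-1}\overline{\chi_0}+O(|x|^{\lambda-1+\delta''})$$
for some $\delta''>0$. The rescalings $r^{-\lambda}u(rx)$ therefore converge in $C^1_{\rm loc}$, at a power rate, to a cone $U$.

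On a fixed annulus their gradients are uniformly Hölder continuous and bounded away from zero. Schauder estimates bound the rescalings in $C^{j,1/2}$ on a smaller annulus. Interpolation gives convergence in $C^j$ at a power rate, which is the claim. $\square$

## 5. Moving the critical point

**Lemma 6.** *Let $\ell\ge1$ and $k_1=2\ell+n+3$. Let $g_0\in C^{k_1}_b(\mathbb R^n)$, with $g_0=0$ if $n\ge3$. Let $y_0\in\mathbb R^n$, and let $B$ be a ball centred at $0$. Then there are $\eta\in(0,1)$ and a cone $U$ as in Lemma 4(b), with $\Gamma=|\nabla U|^p$ of degree $\beta$, such that the following holds.*

*For all $(g,y,R)$ near $(g_0,y_0,I)$ in $C_b^{k_1}\times\mathbb R^n\times SO(n)$ there is a $g$-solution $u_{g,y,R}\in C^1(y+\overline B)$ with*
$$e^{-g(y)}P_g[u_{g,y,R}](y+z)=\Gamma(Rz)+r_{g,R}(y,z),$$
$$|\nabla_y^i\nabla_z^jr_{g,R}(y,z)|\le C|z|^{\beta+\eta-j}\qquad(0\le i,j\le\ell,\ \ 0\ne z\in B). \tag{12}$$
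*The constant is uniform, and $r_{g,R}(y,z)$ is continuous in $g$.*

*Proof.* Away from critical points the equation is
$$\mathcal Q_g(u):=\Delta u+(p-2)\frac{\nabla^2u(\nabla u,\nabla u)}{|\nabla u|^2}+\nabla g\cdot\nabla u=0 .$$
Let $B'$ be a larger concentric ball. For $n=2$, take the solution $u_0=U+w_0$ of Lemma 5(b) for the weight $g_0(y_0+\cdot)$, on a disc containing $\overline{B'}$. For $n\ge3$, take $u_0=U$ and $w_0=0$.

In the coordinates $z=e^t\omega$, $\omega\in S^{n-1}$, a punctured ball is a half-cylinder. Let $H^s_\nu=e^{\nu t}H^s$, where $H^s$ is the Sobolev space of the half-cylinder. Fix $s=\ell+n$.

*Surjectivity of the linearization.* Let $L$ be the linearization of $\mathcal Q_{g_0(y_0+\cdot)}$ at $u_0$. On the half-cylinder, $|z|^2L$ is uniformly elliptic. As $t\to-\infty$, its coefficients converge exponentially, with $k_1-2$ derivatives, to smooth coefficients independent of $t$. For such an operator, the Dirichlet problem is Fredholm from $H^2_\nu(B')$ to $H^0_{\nu-2}(B')$ for all $\nu$ outside a discrete set [K, LM].

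Choose a nonexceptional $\nu=\lambda+\eta$ with $0<\eta<1$, and with $\eta<\eta_0$ if $n=2$. Then $w_0\in H^{s+2}_\nu(B)$.

With no boundary condition imposed, $L:H^2_\nu(B')\to H^0_{\nu-2}(B')$ has closed range, since the range contains a closed subspace of finite codimension. Take a function annihilating the range and extend it by zero. It solves $L^*v=0$ in a neighbourhood of $\overline{B'}$ with the origin removed. By elliptic regularity and unique continuation it vanishes. So $L$ is onto. Extending right sides from $B$ to $B'$ and using interior estimates on unit cylinders, we find that
$$L:H^{s+2}_\nu(B)\to H^s_{\nu-2}(B)\quad\text{is onto.}$$

*The nonlinear map.* We claim that
$$\Psi(g,y,R,w)=\mathcal Q_{g(y+\cdot)}(U\circ R+w),\qquad w\in H^{s+2}_\nu(B),$$
is a $C^\ell$ map into $H^s_{\nu-2}(B)$ near $(g_0,y_0,I,w_0)$.

Put $\mathcal Jv=(|z|^{1-\lambda}\nabla v,\,|z|^{2-\lambda}\nabla^2v)$. Then $|z|^{2-\lambda}\mathcal Q_0(v)$ is a function of $\mathcal Jv$. For the functions $v$ in question, the first component of $\mathcal Jv$ stays away from zero. So we may regard this function as globally smooth. Since $\mathcal Q_0(U\circ R)=0$,
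$$|z|^{2-\lambda}\mathcal Q_0(U\circ R+w)=\mathcal G\big(\mathcal J(U\circ R),\mathcal Jw\big)\cdot\mathcal Jw$$
with $\mathcal G$ smooth. We have $\mathcal Jw\in e^{\eta t}H^s$ and $s>n/2$. So this expression is a smooth function of $(R,w)$ with values in $e^{\eta t}H^s$.

The remaining term of $|z|^{2-\lambda}\Psi$ is
$$e^t\,\nabla g(y+z)\cdot|z|^{1-\lambda}\nabla(U\circ R+w).$$
It lies in $e^{\eta t}H^s$ because $\eta<1$. It is $C^\ell$ in all variables because $k_1\ge s+\ell+2$. This proves the claim.

Apply the implicit function theorem on the orthogonal complement of $\ker L$. It gives a $C^\ell$ family $w(g,y,R)$ with $\Psi=0$. Set $u_{g,y,R}(y+z)=U(Rz)+w(z)$. This function is $C^1$ and solves the equation away from $y$, so it is a weak solution. Sobolev embedding gives
$$|\nabla_y^i\nabla_z^jw|\le C|z|^{\lambda+\eta-j}\qquad(i\le\ell,\ j\le\ell+1).$$
Since $|\nabla(U\circ R+w)|\ge c|z|^{\lambda-1}$, the chain rule gives (12). $\square$

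We now turn these solutions into an elliptic system.

**Lemma 7.** *If $\ell=\ell(n,p)$ is large enough, the following holds for each $g_0$ as in Lemma 6. There are $\eta>0$ and, for $g$ near $g_0$, vector-valued linear operators $T_g$ such that, with uniform constants:*

1. *$\|T_gh\|_0\le CN_g(h)$ for $h\in L^\infty(\Omega)$.*
2. *Let $-m\le s\le10$. If $h\in H^{s-\eta}$ is supported in $\overline\Omega$ and $T_gh\in H^{s+m}$, then $h\in H^s$ and*
$$\|h\|_s\le C\|T_gh\|_{s+m}+C\|h\|_{s-\eta}. \tag{13}$$
3. *If $g_j\to g_0$, and $h_j\to h$ weakly in $H^{-m}$ with supports in $\overline\Omega$, then $T_{g_j}h_j\to T_{g_0}h$ weakly in $L^2$.*

*Proof.* Fix $y_0\in\overline\Omega$ and apply Lemma 6 with $B$ of radius $\operatorname{diam}\Omega+2$. Choose admissible rotations $R_i$ satisfying (9). Let $\chi\in C_c^\infty(B)$ equal $1$ for $|z|\le\operatorname{diam}\Omega+1$. Let $\varphi,\tilde\varphi$ be smooth cutoffs supported in a small neighbourhood of $y_0$, with $\tilde\varphi=1$ near $\operatorname{supp}\varphi$. Define
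$$\mathcal A_ih(y)=\int\chi(z)\Gamma(R_iz)\,h(y+z)\,dz,\qquad \mathcal B_{i,g}h(y)=\tilde\varphi(y)\int\chi(z)\,r_{g,R_i}(y,z)\,h(y+z)\,dz .$$
For $h\in L^\infty(\Omega)$,
$$(\tilde\varphi\mathcal A_i+\mathcal B_{i,g})h(y)=\tilde\varphi(y)e^{-g(y)}\int_\Omega h\,P_g[u_{g,y,R_i}] . \tag{14}$$
The right side is bounded by $CN_g(h)$.

The operator $\mathcal A_i$ is a Fourier multiplier of order $-m$ with principal symbol $\widehat\Gamma(-R_i\xi)$. By (9) there are multipliers $\mathcal M_i$ of order $m$ such that $\sum_i\mathcal M_i\mathcal A_i-I$ is smoothing. The operators $\varphi\mathcal M_i(1-\tilde\varphi)$ are also smoothing. Hence, whenever the right side is finite,
$$\|\varphi h\|_s\le C\sum_i\|\tilde\varphi\mathcal A_ih\|_{s+m}+C\|h\|_{s-1}. \tag{15}$$

The operator $\mathcal B_{i,g}$ has symbol $b(y,\xi)=\tilde\varphi(y)\int e^{iz\cdot\xi}\chi(z)r_{g,R_i}(y,z)\,dz$. For $|\xi|\geq 1$, split this integral smoothly at $|z|\sim1/|\xi|$ and integrate the outer part by parts $\ell$ times. By (12),
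$$|\nabla_y^{j}\nabla_\xi^{j'}b|\le C(1+|\xi|)^{-m-\eta-j'}\qquad(j\le\ell,\ \ j'<\ell-m-1).$$
Sobolev bounds for pseudodifferential operators involve only finitely many symbol seminorms, and their number depends only on $n$ and on bounds for the orders. So we can fix $\ell>m+1$, depending only on $n$ and $m$, such that
$$\|\mathcal B_{i,g}h\|_{s+m}\le C\|h\|_{s-\eta}\qquad(-m\le s\le10). \tag{16}$$

Cover $\overline\Omega$ by finitely many such neighbourhoods, with the functions $\varphi$ forming a partition of unity near $\overline\Omega$. Take the smallest $\eta$. Let $T_g$ be the list of all the operators $\tilde\varphi\mathcal A_i+\mathcal B_{i,g}$. Then (14) gives assertion 1, and (15)–(16) give assertion 2.

For assertion 3, dominated convergence shows that $\mathcal B_{i,g_j}\phi\to\mathcal B_{i,g_0}\phi$ in $L^2$ for test functions $\phi$. By (16) this extends to all $\phi\in H^{-m-\eta}$. By Rellich's theorem, $h_j\to h$ strongly in $H^{-m-\eta}$. The operators $\mathcal A_i$ do not depend on $g$, so assertion 3 follows. $\square$

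## 6. Injectivity

Call a solution *noncritical* if its gradient vanishes nowhere. We use standard consequences of Schauder theory and the implicit function theorem (compare [CF, LL]). Let $g\in C^j$, $j\ge2$. Noncritical $g$-solutions are locally $C^{j,1/2}$. Near a noncritical solution $u\in C^{j,1/2}(\overline D)$ on a smooth bounded domain $D$, the solution of the Dirichlet problem depends smoothly, in $C^{j,1/2}(\overline D)$, on the weight in $C^j$ and the data in $C^{j,1/2}$.

The derivative of the DN map at $u|_{\partial D}$ is the DN map of $\operatorname{div}(A\nabla\cdot)$, where
$$A=c\Big(I+(p-2)\frac{\nabla u\otimes\nabla u}{|\nabla u|^2}\Big),\qquad c=e^g|\nabla u|^{p-2}.$$
Since $A\nabla u=(p-1)c\nabla u$, we have
$$\operatorname{div}(A\nabla u)=0,\qquad \mathcal S(A,u):=A-\frac{p-2}{p-1}\,\frac{A\nabla u\otimes A\nabla u}{A\nabla u\cdot\nabla u}=cI. \tag{17}$$

Conductivities transform by $\Phi_*A=\big(D\Phi\,A\,D\Phi^T/|\det D\Phi|\big)\circ\Phi^{-1}$. The expression $\mathcal S$ is covariant:
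$$\mathcal S(\Phi_*A,u\circ\Phi^{-1})=\Phi_*\mathcal S(A,u).$$
The idea of using the special form of $A$ to remove the coordinate freedom comes from [CF].

**Lemma 8.** *Let $g_0\in C^{k_1}_b(\mathbb R^n)$, with $g_0=0$ if $n\ge3$, and let $D$ be an open ball containing $\overline\Omega$. Let $h\in H^{10}(\mathbb R^n)$ be real and supported in $\overline\Omega$. If $\int h\,P_{g_0}[u]=0$ for every noncritical $g_0$-solution $u$ in $D$, then $h=0$.*

*Proof for $n\ge3$.* Wolff's $p$-harmonic function is $e^{x_1}w(x_2)$, where $w$ is periodic and $(w,w')$ never vanishes [SZ, Lemma 3.1]. Average its power density over translations in $x_2$, and then rotate and dilate. We obtain $\int h\,e^{\xi\cdot x}\,dx=0$ for all real $\xi\neq0$. Hence $h=0$.

*Proof for $n=2$.* Here $h\in C^8$.

*Step 1: an orthogonality relation.* By Lemma 5(a) there is a noncritical $g_0$-solution $u$ near $\overline D$. Let $u_t$ be the $(g_0+th)$-solution in $D$ with the same boundary values. Let $A_t,c_t$ be the associated coefficients. Dots denote derivatives at $t=0$, and we omit the subscript $0$.

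Consider energies and DN maps on $D$. For $f$ near $u|_{\partial D}$, the $g_0$-solution $u^f$ is noncritical. Hence
$$\partial_tE_{g_0+th}(f)\big|_{t=0}=\frac1p\int h\,P_{g_0}[u^f]=0 .$$
Differentiating in $f$ and using $dE=\Lambda$ gives $\partial_t\Lambda_{g_0+th}(f)|_{t=0}=0$.

In particular, $\dot u$ has zero Cauchy data on $\partial D$. It solves $\operatorname{div}(A\nabla\dot u)=0$ near $\partial D$, so it vanishes there by unique continuation. Thus $\dot A$ has compact support in $D$. Differentiating once more in $f$ gives
$$\int_D\dot A\nabla v_1\cdot\nabla v_2=0\qquad\text{whenever }v_j\in H^1(D),\ \ \operatorname{div}(A\nabla v_j)=0. \tag{18}$$

*Step 2: $\dot A$ is an infinitesimal change of coordinates.* For a vector field $X$, put
$$\mathcal L_XA=(X\cdot\nabla)A+(\operatorname{div}X)A-(DX)A-A(DX)^T .$$
If $\operatorname{div}(A\nabla v)=0$, then coordinate invariance gives
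$$\operatorname{div}\big(\mathcal L_XA\,\nabla v+A\nabla(X\cdot\nabla v)\big)=0. \tag{19}$$
So (18) also holds with $\mathcal L_XA$ in place of $\dot A$, provided $X$ has compact support in $D$. We show that $\dot A=\mathcal L_XA$ for such an $X$.

Extend $A$ to the plane, equal to $I$ near infinity. For this step, use global isothermal coordinates, in which $A=\sigma I$. In these coordinates $\sigma$ and $\dot A$ are at least $C^5$. Let $\zeta=(1,i)$ and $z=x_1+ix_2$.

For holomorphic polynomials $H_\pm$ and large $\tau$, the standard complex geometrical optics construction [SyU] gives solutions on a large disc of the form
$$v_\pm=\sigma^{-1/2}e^{\pm i\tau z}\big(H_\pm(z)+r_\pm\big),\qquad \tau\|r_\pm\|_{L^2}+\|\nabla r_\pm\|_{L^2}\le C .$$
Insert them in (18), divide by $\tau^2$, and let $\tau\to\infty$. We find that $F=\sigma^{-1}\dot A\zeta\cdot\zeta$ satisfies $\int Fz^j\,dx=0$ for all $j\ge0$. So the Cauchy transform of $F$ vanishes on the unbounded component of the complement of $\operatorname{supp}F$. Hence the equation $-4\bar\partial(X_1+iX_2)=F$ has a solution $X$ with compact support in $D$.

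A direct computation gives
$$\mathcal L_X(\sigma I)\zeta\cdot\zeta=-4\sigma\,\bar\partial(X_1+iX_2). \tag{20}$$
A real symmetric matrix $Y$ with $Y\zeta\cdot\zeta=0$ is scalar. Therefore $\dot A-\mathcal L_XA=b\sigma I$, where $b\in C^4$ has compact support in $D$. By (18),
$$0=2\int b\sigma\nabla v_1\cdot\nabla v_2=\int\operatorname{div}(\sigma\nabla b)\,v_1v_2 .$$

We now use Bukhgeim's completeness theorem [Bu] (see also [Bl]). On a disc, with a potential $Q\in C^2$, a function in $C^2_c$ that is orthogonal to all products of two solutions of $\Delta w=Qw$ is zero. Apply it with $w=\sigma^{1/2}v$ and $Q=\sigma^{-1/2}\Delta\sigma^{1/2}$. We get $\operatorname{div}(\sigma\nabla b)=0$, so $b=0$. Thus $\dot A=\mathcal L_XA$, and this identity also holds in the original coordinates.

*Step 3: $X=0$.* Differentiate $\operatorname{div}(A_t\nabla u_t)=0$ and compare with (19) for $v=u$. The function $\dot u-X\cdot\nabla u$ solves $\operatorname{div}(A\nabla\cdot)=0$ with zero boundary values. So $\dot u=X\cdot\nabla u$.

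Differentiating $\mathcal S(A_t,u_t)=c_tI$ and using covariance now gives $\dot c\,I=\mathcal L_X(cI)$. By (20), with $c$ in place of $\sigma$, the function $X_1+iX_2$ is holomorphic in the original coordinates. It has compact support, so $X=0$. Hence $\dot u=0$ and $0=\dot c=hc$. Thus $h=0$. $\square$

*Proof of Proposition 3.* We adapt the argument of [CF]. Extend $g_1$ to the plane. By Lemma 5(a) there is a noncritical $g_1$-solution $u_1$ near $\overline\Omega$. Let $u_2$ be the $g_2$-solution in $\Omega$ with the same trace. Its gradient is Hölder continuous on $\overline\Omega$ [L].

On $\partial\Omega$, the tangential derivatives of $u_1$ and $u_2$ agree. Their normal derivatives have the same sign, because the fluxes agree. So $\nabla u_1\cdot\nabla u_2>0$ on $\partial\Omega$, and $\nabla u_2$ has total winding number zero there. For Lipschitz weights in the plane, the critical points of a nonconstant solution are isolated, and the gradient has negative index at each of them [AS]. Hence $u_2$ is noncritical on $\overline\Omega$, and $u_2\in C^{2,1/2}(\overline\Omega)$ by Schauder theory.

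The matrices $A_1,A_2$ therefore have the same linear DN map. Extend both by $I$ to a disc $D\supset\overline\Omega$. If $v_j$ solves $\operatorname{div}(A_j\nabla v_j)=0$ in $D$ and $v_1=v_2$ on $\partial D$, then $v_1=v_2$ on $D\setminus\Omega$. So the DN maps on $\partial D$ agree. By the planar uniqueness theorem for bounded, uniformly elliptic anisotropic conductivities [ALP], $A_2=\Phi_*A_1$ for a quasiconformal map $\Phi$ of $D$ fixing $\partial D$.

Thus $v_1=v_2\circ\Phi$ for all such pairs. Solutions separate the points of $D$, because the $A_2$-harmonic extension of the identity map of $\partial D$ is injective [AN]. Hence $\Phi$ is the identity on $D\setminus\Omega$.

The first identity in (17) now gives $u_1=u_2\circ\Phi$. The second gives $\Phi_*(c_1I)=c_2I$ almost everywhere in $\Omega$. So $\Phi$ is conformal in $D$, and therefore it is the identity. We conclude that $u_1=u_2$ and $c_1=c_2$, so $g_1=g_2$. $\square$

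## 7. Proof of Proposition 2

Take $\ell$ from Lemma 7 and $k_1=2\ell+n+3$. Suppose the proposition fails. Then there are $g_j\to g_0$ in $C_b^{k_1}$ and $h_j\in L^\infty(\Omega)$ with
$$\|h_j\|_{-m}=1,\qquad N_{g_j}(h_j)\to0 .$$
Along a subsequence, $h_j\to h$ weakly in $H^{-m}$ and strongly in $H^{-m-\eta}$, with $\operatorname{supp}h\subset\overline\Omega$.

By Lemma 7, $T_{g_j}h_j\to0$ in $L^2$. So (13) with $s=-m$ gives $h\ne0$. Lemma 7 also gives $T_{g_0}h=0$. Applying (13) finitely many times shows that $h\in H^{10}$.

Let $u$ be a noncritical $g_0$-solution in a ball $D\supset\overline\Omega$. On a slightly smaller closed ball there are $g_j$-solutions $u_j$ converging to $u$ in $C^{k_1}$. Since $k_1-1\ge m$, we have $P_{g_j}[u_j]\to P_{g_0}[u]$ in $H^m$ near $\overline\Omega$. Therefore
$$\Big|\int h\,P_{g_0}[u]\Big|=\lim_{j\to\infty}\Big|\int h_j\,P_{g_j}[u_j]\Big|\le C\lim_{j\to\infty}N_{g_j}(h_j)=0 .$$
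Lemma 8 gives $h=0$, a contradiction. This proves Proposition 2 and completes the proofs of Theorems A and B. $\square$
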